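\documentclass[a4paper,reqno]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{oss}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathcal E}
\newcommand{\G}{\mathcal G}
\newcommand{\Q}{\mathcal Q}
\newcommand{\T}{\mathcal T}
\newcommand{\M}{\mathcal M}
\newcommand{\D}{\mathcal D}
\newcommand{\hs}{\mathcal H^2}
\newcommand{\e}{\varepsilon}
\newcommand{\sm}{\setminus}
\newcommand{\wt}{\widetilde}
\newcommand{\res}{\llcorner}
\newcommand{\pr}{\Gamma^{\rm pr}}
\newcommand{\dd}{\,\mathrm d}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\Dev}{Dev}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dv}{div}

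\title[Griffith's criterion in three-dimensional elasticity]{Griffith's criterion and closedness of cracks for quasistatic fracture in three-dimensional linearized elasticity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study quasistatic evolutions of the Francfort--Marigo model for a three-dimensional linearly elastic body, with no assumption on the crack path. We prove a form of Griffith's criterion. At almost every progressively broken point, and at the instant when it breaks, strain and crack admit a blow-up which minimizes the static Griffith functional and has a planar crack with front through that point. In this blow-up the energy release rate equals the toughness. The estimates behind this result also show that the crack is closed in the body up to a negligible set, and that time-discrete cracks converge as closed sets.
\end{abstract}

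\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This paper concerns the growth in time of cracks governed by the Griffith functional
\begin{equation}\label{griffith}
\int_{\Omega\sm K}\C\,\E u:\E u\dd x+\hs(K).
\end{equation}
Here $\Omega\subset\R^3$ is an elastic body, $K$ is a closed crack, $\E u$ is the symmetrized gradient of the displacement, $\C$ is the elasticity tensor, and the toughness is normalized to $1$. A single minimization of \eqref{griffith} is well understood. Weak minimizers exist in the space $GSBD$ \cite{DM,CC}.Their jump set is essentially closed \cite{CFI,CCI}, as in the scalar theory of \cite{DCL}, and uniformly rectifiable \cite{Lab}. The functional is also the limit of computable energies, such as the finite-difference models of Crismale, Scilla and Solombrino \cite{CSS}, which were the starting point of this work.

In the model of Francfort and Marigo \cite{FM} the minimization is repeated as the load varies, the crack being never allowed to heal, and the time step is sent to zero. Existence of the limit evolution was proved for planar cracks with a bounded number of components in \cite{DT,Cha}, for energies depending on the full gradient in \cite{FL,DFT}, and for planar linearized elasticity by Friedrich and Solombrino \cite{FS}; see \cite{CF} for a recent account. Without topological constraints, the crack so obtained is only a rectifiable set. Two basic questions follow. Does it obey Griffith's criterion, which the model was designed to extend? And is it a closed set, as \eqref{griffith} requires?

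On the first question, the published results known to us are planar and need information on the crack. Dal Maso and Toader \cite{DT} derive the criterion along regular paths, and energy release rates for kinking or non-smooth connected cracks are studied in \cite{CFM,BCL}. The second question was answered by Babadjian and Giacomini \cite{BG} for two-dimensional antiplane shear. Their argument is planar: it adds up lower bounds on length along a chain of balls. In space, such a chain does not prevent infinitely many small increments from building thin ribbons which fill the body.

\medskip\noindent\emph{Our results:} We address both questions in three-dimensional linearized elasticity, for an arbitrary constant tensor $\C$ and for every quasistatic evolution.

Theorem~\ref{t:griffith} is Griffith's criterion. At almost every point which is not broken by a jump in time, the state at the breaking time has a blow-up in which irreversibility has disappeared: the limit is a nontrivial minimizer of the static functional. Its crack is planar, and its energy release rate equals the toughness. Theorem~\ref{t:closed} shows that the crack is essentially closed, with a density lower bound that is uniform in the time step. So that these statements are not vacuous, Theorem~\ref{t:exist} constructs evolutions by the scheme of \cite{FL,FS}, and shows that the time-discrete cracks converge as closed sets.

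The results have three limitations. They concern the interior of $\Omega$. The density bound loses a power of a logarithm. The blow-up is taken along a suitable sequence of radii, and we do not prove that its front is straight.

The main tool is a local estimate (Proposition~\ref{p:local}): if $n$ successive minimizations produce a small crack in a ball, then the crack in a smaller ball is much smaller, up to a power of $\log n$. To prove it we charge the energy released at each step to the loss of stiffness of the ball. This loss is measured by traces and log-determinants of finite-dimensional quadratic forms, much as in the potential arguments of online learning \cite[Chapter~11]{CL}. The dimension enters through a count. If the crack has area $\theta$, it meets a typical sphere in about $\theta/\ell$ cubes of side $\ell$, and cutting through them costs $\theta\ell$. The product $\theta^2$ does not depend on $\ell$.

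Neither a maximum principle nor a coarea formula is available for the symmetrized gradient. Very soft deformation modes are handled instead by a piecewise Korn--Poincar\'e estimate with quasi-polynomial constant, which we deduce from Menger's theorem. Piecewise Korn inequalities in the plane are due to Friedrich \cite{Fr}; see also \cite{FS}. Finally, the energy balance shows that a continuous evolution is a chain of $n$ minimizations up to a total error $n^{-1/2}$. This power beats all the logarithmic losses.

\medskip\noindent\emph{Outline of the paper:} Section~\ref{s:prel} collects notation and preliminary results, and Section~\ref{s:model} states the theorems. Section~\ref{s:korn} contains the Korn--Poincar\'e estimate and Section~\ref{s:local} the local estimate. Closedness is proved in Section~\ref{s:closed}, Griffith's criterion in Section~\ref{s:griffith}, and existence in Section~\ref{s:exist}.

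\section{Preliminaries}\label{s:prel}

\subsection{Notation}
We fix a symmetric positive definite tensor $\C$ on symmetric $3\times3$ matrices, and set $\langle\xi,\xi'\rangle_A=\int_A\C\xi:\xi'\dd x$ and $\|\xi\|_A^2=\langle\xi,\xi\rangle_A$. An \emph{equilibrium} is an $H^1$ solution of $\dv\C\E v=0$. A \emph{rigid motion} is an affine map with skew-symmetric gradient. A \emph{crack} is a countably rectifiable Borel set of finite $\hs$ measure; inclusions between cracks hold up to $\hs$-null sets. We write
\[
\G(u,\Gamma;A)=\|\E u\|_A^2+\hs(\Gamma\cap A).
\]
Lebesgue measure is $|\cdot|$, and $\Per(P)=\hs(\partial^*P)$. Dyadic cubes are half-open. A cube $Q$ of \emph{level} $j$ has side $\ell_Q=2^{-j}$ and centre $x_Q$, and $Q^*=B_{2\ell_Q}(x_Q)$. We put $\Q=(-8,8)^3$. The constants $C$, and a small constant $\e_0$, depend only on $\C$; from Section~\ref{s:closed} on, $C$ may also depend on the data. We use \cite{AFP} for geometric measure theory and \cite{GM} for elliptic systems.

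\subsection{$GSBD$ functions}
We refer to \cite{DM} for the space $GSBD^2(A)$ of generalized special functions of bounded deformation with $\E u\in L^2$ and $\hs(J_u)<\infty$. It is a vector space containing $H^1$. It is stable under multiplication by characteristic functions of sets of finite perimeter, and its elements have one-sided traces $\hs$-a.e.\ on $C^1$ surfaces.

\begin{thm}[{\cite[Theorem~1.2, Remark~4.3]{CCS}}]\label{t:ccs}
Let $A$ be a bounded Lipschitz domain and $u\in GSBD^2(A)$. There are $\omega\subset A$ and $w\in H^1(A;\R^3)$ with
\[
w=u\text{ in }A\sm\omega,\qquad \Per(\omega)\le C_A\hs(J_u),\qquad\|\E w\|_A\le C_A\|\E u\|_A.
\]
The constant is scale invariant and depends on $A$ only through its Lipschitz character.
\end{thm}

In particular $|\omega|\le C\hs(J_u)^{3/2}$. Let $A$ be a ball of radius $\ell$ and $\xi$ a symmetric matrix. Applying the theorem and Korn's inequality to $u-\xi x$, we may also find an affine map $a$ with
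\begin{equation}\label{pk}
\E a=\xi,\qquad\ell^{-1}\|w-a\|_{L^2(A)}+\|\nabla(w-a)\|_{L^2(A)}\le C\|\E u-\xi\|_A.
\end{equation}
We often use that an affine map is controlled on a ball by its values on any subset of comparable volume.

\begin{thm}[{\cite[Theorem~1.1]{CC}}]\label{t:cc}
Let $A$ be bounded and open, and $\sup_n\G(u_n,J_{u_n};A)<\infty$. Along a subsequence, the set $A^\infty=\{|u_n|\to\infty\}$ has finite perimeter, and there is $u\in GSBD^2(A)$, vanishing on $A^\infty$, with the following properties. In $A\sm A^\infty$ we have $u_n\to u$ a.e.\ and $\E u_n\rightharpoonup\E u$ in $L^2$. For every open $A'\subset A$ we have $\hs(J_u\cap A')\le\liminf_n\hs(J_{u_n}\cap A')$.
\end{thm}

In this situation we write $u_n\rightsquigarrow u$.

\subsection{A lemma on nested subspaces}

\begin{lem}\label{l:hilbert}
Let $V_0\subset\dots\subset V_n$ be closed subspaces of a Hilbert space $H$. Let $X_i$ be finitely many subspaces of dimension at most $N$, and $Y_1,\dots,Y_m$ subspaces with $\dim Y_j\le N_j$. Put $Z_j=Y_j+\dots+Y_m$ and $Z_{m+1}=\{0\}$. For $1\le k\le n$ let
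\[
f_k=\sum_ix_{k,i}+\sum_jy_{k,j},\qquad x_{k,i}\in X_i,\quad|x_{k,i}|\le c_i,\quad y_{k,j}\in Y_j,\quad|y_{k,j}|\le L.
\]
Let $a_1,\dots,a_m\ge0=a_{m+1}$ and $\e>0$, and assume that for all $k,j$
\begin{equation}\label{h1}
\dist(f_k,V_k)^2-\dist(f_k,V_k+Z_j)^2\le a_j+\e.
\end{equation}
Then
\begin{multline*}
\sum_{k=1}^n\min_{1\le j\le m+1}\big\{\dist(f_k,V_{k-1}+Z_j)^2-\dist(f_k,V_k)^2+2a_j\big\}\\
\le CN\Big(\sum_ic_i\Big)^2+Cm\log\Big(2+\frac{mL^2}\e\Big)\sum_jN_ja_j+Cnm\e.
\end{multline*}
\end{lem}

\begin{proof}
Let $s^2=\e/(mL^2)$. In $H\oplus Y_1\oplus\dots\oplus Y_m$, replace each $y\in Y_j$ by the vector with component $y$ in $H$ and $sy$ in the $j$-th new summand, and change $f_k$, $Z_j$ accordingly. No distance in the statement decreases, and $\dist(f_k,V_k)^2$ increases by at most $\e$. So we may work in the new space, with $2\e$ in \eqref{h1}. There the quadratic forms $q_{k,j}(y)=\dist(y,V_k+Z_{j+1})^2$ on $Y_j$ decrease in $k$, and lie between $s^2$ and $1+s^2$ times the original squared norm. Let $1+\kappa_{k,j}$ be the maximum of $q_{k-1,j}/q_{k,j}$. It is at most the ratio of the determinants, so
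\begin{equation}\label{h2}
\sum_k\min\{1,\kappa_{k,j}\}\le2N_j\log(1+s^{-2}).
\end{equation}

Let $P_{k,j}$ be the orthogonal projection onto $(V_k+Z_j)\ominus(V_{k-1}+Z_j)$, and $r_{k,j}=|P_{k,j}f_k|$. The $P_{k,1}$ vanish on $Z_1$ and are mutually orthogonal. Hence the squared Hilbert--Schmidt norms of their restrictions to $X_i$ add up to at most $N$, and Minkowski's inequality gives
\begin{equation}\label{h3}
\sum_kr_{k,1}^2\le N\Big(\sum_ic_i\Big)^2.
\end{equation}
Next we claim that, omitting the index $k$,
\begin{equation}\label{h4}
r_{j+1}\le\sqrt{1+\kappa_j}\,r_j+\sqrt{\kappa_j(a_j+2\e)}.
\end{equation}
Put $U'=V_{k-1}+Z_{j+1}$ and $U=V_k+Z_{j+1}$, and let $p$ be the projection of $f_k$ onto $U+Y_j$. Then $p=u'+y+z$ with $u'\in U'$, $y\in Y_j$, $|z|=r_j$, and $\dist(p,U)^2\le a_j+2\e$ by \eqref{h1}. Moreover $|P_{j+1}y|^2=q_{k-1,j}(y)-q_{k,j}(y)\le\kappa_j\dist(y,U)^2$. Therefore
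\[
r_{j+1}=|P_{j+1}p|\le|P_{j+1}z|+\sqrt{\kappa_j}\,\big(\dist(z,U)+\dist(p,U)\big).
\]
Since $|P_{j+1}z|^2+\dist(z,U)^2\le|z|^2$, this proves \eqref{h4}.

Given $k$, let $j_*$ be the first index with $\kappa_{j_*}>1/m$, or $m+1$ if there is none. The expression in braces at $j_*$ is at most $r_{j_*}^2+2a_{j_*}$. By \eqref{h4} and the choice of $j_*$, this is at most $Cr_1^2+Cm\sum_j\min\{1,\kappa_j\}a_j+Cm\e$. Sum over $k$ and use \eqref{h2}, \eqref{h3}.
\end{proof}

\section{The evolution model and the main results}\label{s:model}

Let $\Omega\subset\wt\Omega\subset\R^3$ be bounded Lipschitz domains. As in \cite{FS,CSS}, the Dirichlet condition on $\wt\Omega\cap\partial\Omega$ is imposed by prescribing the displacement in $\wt\Omega\sm\Omega$. Given $g\in W^{1,1}(0,T;H^1(\wt\Omega;\R^3))$, put
\[
AD(t)=\{v\in GSBD^2(\wt\Omega):v=g(t)\text{ a.e.\ in }\wt\Omega\sm\Omega\},\qquad V(s,t)=\int_s^t\|\E\dot g\|.
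\]
Norms and energies with no indicated set refer to $\wt\Omega$. The initial crack $K_0\subset\Omega$ is relatively closed, and may be empty.

\begin{defn}
A \emph{quasistatic evolution} is a family of displacements $u(t)\in AD(t)$ and cracks $\Gamma(t)\subset\wt\Omega\cap\overline\Omega$ with $K_0\cup J_{u(t)}\subset\Gamma(t)$, $t\in[0,T]$, such that:
\begin{itemize}
\item[(a)] $\G(u(0),\Gamma(0))\le\G(v,K_0\cup J_v)$ for all $v\in AD(0)$;
\item[(b)] $\Gamma(s)\subset\Gamma(t)$ for $s\le t$;
\item[(c)] $\G(u(t),\Gamma(t))\le\G(v,\Gamma(t)\cup J_v)$ for all $t$ and all $v\in AD(t)$;
\item[(d)] $\G(u(t),\Gamma(t))=\G(u(0),\Gamma(0))+2\int_0^t\langle\E u,\E\dot g\rangle$ for all $t$.
\end{itemize}
An \emph{incremental evolution} on $0=t_0<\dots<t_N=T$ is defined recursively: $u(t_k)$ minimizes $\G(v,\Gamma(t_{k-1})\cup J_v)$ in $AD(t_k)$, and $\Gamma(t_k)=\Gamma(t_{k-1})\cup J_{u(t_k)}$, with $\Gamma(t_{-1})=K_0$. We extend it as a constant to each $[t_k,t_{k+1})$.
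\end{defn}

The \emph{breaking time} of $x\in\Gamma(T)$ is the infimum $\tau(x)$ of the times $t\in\mathbb Q\cup\{T\}$ with $x\in\Gamma(t)$. The \emph{progressive part} $\pr$ consists of the points $x\in\Omega\cap\Gamma(T)\sm\Gamma(0)$ such that $t\mapsto\hs(\Gamma(t))$ is continuous at $\tau(x)$. The rest of the crack in $\Omega$ is present at time $0$ or is created at the countably many jump times.

\begin{thm}[Griffith's criterion]\label{t:griffith}
Let $(u,\Gamma)$ be a quasistatic evolution. For $\hs$-a.e.\ $x\in\pr$, with $\Pi$ the tangent plane to $\Gamma(T)$ at $x$, there are radii $r_l\to0$ and a map $U$, belonging to $H^1(B_R\sm\Pi;\R^3)$ for all $R$, such that
\[
r_l^{1/2}\,\E u(\tau(x))(x+r_l\,\cdot)\to\E U\ \text{ in }L^2_{\rm loc},\qquad
\hs\res\frac{\Gamma(\tau(x))-x}{r_l}\stackrel*\rightharpoonup\hs\res J_U,
\]
and the following hold.
\begin{itemize}
\item[(i)] Both $J_U$ and $\Pi\sm J_U$ have positive area in every ball centred at $0$.
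\item[(ii)] $\G(U,J_U;B_R)\le\G(W,J_W;B_R)$ for all $R$ and all $W\in GSBD^2(B_R)$ with $\{W\ne U\}\Subset B_R$.
\item[(iii)] For every $X\in C^1_c(\R^3;\R^3)$,
\begin{equation}\label{gtheta}
\int_{\R^3}\big(2\,\C\E U:(\nabla U\nabla X)-(\C\E U:\E U)\dv X\big)\dd y=\int_{J_U}\dv_\Pi X\dd\hs.
\end{equation}
\end{itemize}
\end{thm}

\begin{oss}
The left-hand side of \eqref{gtheta} is the energy release rate for the virtual displacement $X$ of the crack, in the domain form of \cite{DD}. If $J_U$ is bounded by a regular curve with outer conormal $\nu$, the right-hand side is $\int_{\partial J_U}X\cdot\nu\dd\mathcal H^1$. So for $X$ tangent to $\Pi$ the identity is Griffith's equality along the front. For $X$ normal to $\Pi$ it says that the transversal driving force vanishes.
\end{oss}

For both kinds of evolution we set $K(t)=K_0\cup\big(\Omega\cap\supp(\hs\res\Gamma(t))\big)$.

\begin{thm}[Closedness]\label{t:closed}
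There is $r_0>0$, depending only on the data, such that every quasistatic or incremental evolution satisfies
\begin{equation}\label{density}
\hs(\Gamma(t)\cap B_r(x))\ge r^2|\log r|^{-61}\qquad\text{if }x\in K(t),\ r\le r_0,\ B_r(x)\subset\Omega\sm K_0.
\end{equation}
For a quasistatic evolution and every $t$, we have $\hs(K(t)\sm\Gamma(t))=0$, and $u(t)$ is an analytic solution of $\dv\C\E u=0$ in $\Omega\sm K(t)$.
\end{thm}

\begin{thm}[Existence and convergence]\label{t:exist}
Let $(u_n,\Gamma_n)$ be incremental evolutions on nested partitions whose union $\T$ is dense in $[0,T]$. There are a quasistatic evolution $(u,\Gamma)$ and a subsequence such that, for every $t\in\T$, we have $\E u_n(t)\to\E u(t)$ in $L^2$, $\hs(\Gamma_n(t))\to\hs(\Gamma(t))$, and $K_n(t)\to K(t)$ in $\Omega$ in the sense of Kuratowski.
\end{thm}

\section{A piecewise Korn--Poincar\'e estimate}\label{s:korn}

\begin{prop}\label{p:korn}
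Let $M\ge2$, $0<\delta\le\frac12$, and $\G(u,J_u;B_{20})\le M$. There are a partition of $\Q$ into at most $N(M,\delta)$ sets $P_i$ of finite perimeter, and rigid motions $a_i$, such that $z=\sum_ia_i\chi_{P_i}$ satisfies
\[
\hs\Big(\Q\cap\bigcup_i\partial^*P_i\sm J_u\Big)\le\delta,\qquad|\{x\in\Q:|u-z|>\Lambda\}|\le\delta,\qquad\Lambda=\exp\big(C\log^2(M/\delta)\big).
\]
\end{prop}

In this section, cubes are dyadic cubes of positive level contained in $\overline\Q$. Call $Q$ \emph{tame} if $\G(u,J_u;Q^*)\le\e_0\ell_Q^2$, and \emph{wild} otherwise. There are at most $CM4^j$ wild cubes of level $j$. For tame $Q$, let $a_Q$ be the rigid motion given by \eqref{pk} in $Q^*$ with $\xi=0$. Put $|b|_Q=|b(x_Q)|+\ell_Q|\nabla b|$. If two tame cubes touch and their levels differ by at most one, then
\begin{equation}\label{neigh}
|a_Q-a_{Q'}|_Q\le C\ell_Q^{1/2}.
\end{equation}
A point is \emph{$j$-regular} if all cubes of level at least $j$ containing it are tame.

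\begin{lem}\label{l:cut}
Let $Q_0,Q_1$ be tame cubes of level $j_0$ with
\[
\sup_\Q|a_{Q_1}-a_{Q_0}|>\Lambda_0:=\exp\big(C_1(j_0+\log^2(M/\delta))\big),
\]
where $C_1$ is a large constant. Then there is $P\subset\Q$ with $\hs(\Q\cap\partial^*P\sm J_u)\le6\delta$ which, up to null sets, contains the $j_0$-regular points of $Q_0$ and none of those of $Q_1$.
\end{lem}

\begin{proof}
Fix $J>j_0$. Until the last paragraph of the proof, regularity refers only to levels up to $J$. Consider the graph whose vertices are the tame cubes of level $J$, adjacent when they share a face. The sources and the sinks are the vertices made of $j_0$-regular points of $Q_0$ and of $Q_1$, respectively. We claim that there are at most $\delta4^J$ vertex-disjoint paths from sources to sinks. Suppose that there are more.

\smallskip\noindent\textbf{Step 1: a typical curve.} For each path, join the lower corners of its cubes by segments, and translate the resulting curve by a uniformly distributed vector of $(0,2^{-J})^3$. Giving mass $4^{-J}$ to each path, we obtain a measure $\pi$ on curves, of mass larger than $\delta$. By disjointness,
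\[
\int\mathcal H^1(\gamma\cap A)\dd\pi(\gamma)\le C|A|\qquad\text{for all Borel sets }A.
\]
By \eqref{neigh}, $Q_0$ and $Q_1$ do not touch, so all curves have diameter at least $2^{-j_0}$. Hence the curves meeting a ball of radius $r\le2^{-j_0}/4$ have mass at most $Cr^2$.

Put $L_j=C_0j^2M/\delta$, with $C_0$ large, and $\rho_j=2L_j2^{-j}$. Let $U_j$ be the union of the tripled wild cubes of levels $j,\dots,J$, so that $|U_j|\le CM2^{-j}$. Call a pair $R,R'$ of tame cubes of level $j$ \emph{close} if both are within distance $\rho_j$ of the same wild cube of level $j$. There are at most $CM4^jL_j^6$ close pairs. For such a pair and $b=a_{R'}-a_R$, let
\[
T_{R,R'}=\{y\in B_{2\rho_j}(x_R):|b(y)|<L_j^{-9}|b|_R\}.
\]
If this set is nonempty, then $|b|_R\le C\rho_j|\nabla b|$. A nonzero skew-symmetric matrix has a line as its kernel, so $T_{R,R'}$ lies within $C\rho_jL_j^{-9}$ of a line. Covering it by $CL_j^9$ balls, we see that the curves meeting it have mass at most $C\rho_j^2L_j^{-9}$. By Chebyshev's inequality, the curves which violate one of the conditions
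\begin{equation}\label{typical}
\mathcal H^1(\gamma)\le L_{j_0},\qquad\mathcal H^1(\gamma\cap U_j)\le L_j2^{-j},\qquad\gamma\cap T_{R,R'}=\emptyset
\end{equation}
for some $j_0\le j\le J$ or some close pair have mass at most $C\sum_jM/L_j<\delta$. Fix a curve $\gamma$ satisfying \eqref{typical}, parametrized by arc length.

\smallskip\noindent\textbf{Step 2: a tree of intervals.} For $j=j_0,\dots,J$, choose a maximal $2^{-j}$-separated set of parameters $s$ with $\gamma(s)$ $j$-regular, containing the endpoints and the set chosen at level $j-1$. This gives nested partitions. By \eqref{typical}, the intervals of level $j$ have lengths between $2^{-j}$ and $\rho_j$, so each has at most $4L_j$ children. For an interval $I=[s,t]$ of level $j$, let $R,R'$ be the cubes of level $j$ containing $\gamma(s),\gamma(t)$, and put
\[
b_I=a_{R'}-a_R,\qquad|b_I|=|b_I|_R,\qquad\beta(I)=\min_{y\in\gamma(I)}|b_I(y)|.
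\]
Call $I$ \emph{bad} if $\gamma(I)$ meets a wild cube of level $j$. A bad interval spends length at least $2^{-j}$ in $U_j$. So there are at most $L_j$ bad intervals of level $j$, and there are none of level $J$. From \eqref{neigh} and \eqref{typical} we get
\begin{gather}
|b_I|\le CL_j^22^{-j/2}\ \text{ if $I$ is not bad},\qquad\beta(I)\ge L_j^{-9}|b_I|\ \text{ if $I$ is bad},\label{tree1}\\
\Big|b_I-\sum_{I'\text{ child of }I}b_{I'}\Big|\le CL_j2^{-j/2}\quad\text{on }\gamma(I).\label{tree2}
\end{gather}
Give weight $L_i^{-2}$ to each bad interval of level $i$. Let $w(I)$ be the total weight of $I$ and of its descendants. For a bad interval of level $j$ we have $L_j^{-2}\le w(I)\le\sum_iL_i^{-1}\le\frac12$.

\smallskip\noindent\textbf{Step 3: descent.} Let $I$ be a bad interval of level $j<J$ with $\beta:=\beta(I)\ge L_j^{20}2^{-j/2}$. Call a child $I'$ \emph{large} if $|b_{I'}|\ge\beta L_j^{-4}$. Large children are bad, by \eqref{tree1}. On $\gamma(I)$, the other children and the error in \eqref{tree2} contribute at most $\beta/L_j$. So there is a large child. If there is exactly one, it satisfies $\beta(I')\ge(1-1/L_j)\beta$. If there are several, one of them satisfies $w(I')\le w(I)/2$ and $\beta(I')\ge L_{j+1}^{-13}\beta$.

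Repeat this choice, starting from an interval $I_{j_0}$. Because of the bounds on $w$, the second case occurs at most $2\log_2L_j$ times before we reach level $j$. Thus $\beta(I_j)\ge\frac12L_j^{-26\log_2L_j}\beta(I_{j_0})$, and the descent continues down to level $J$ provided that $I_{j_0}$ is bad and
\[
\beta(I_{j_0})\ge\sup_{j\ge1}2L_j^{20+26\log_2L_j}2^{-j/2}.
\]
The supremum is at most $\exp(C\log^2(M/\delta))$. Now $a_{Q_1}-a_{Q_0}$ is the sum of at most $L_{j_0}2^{j_0}$ terms $b_I$ of level $j_0$, so one of them has $|b_I|\ge\Lambda_0/(CL_{j_0}4^{j_0})$. By \eqref{tree1}, it is an admissible starting interval if $C_1$ is large. We arrive at a bad interval of level $J$, which is absurd. The claim is proved.

\smallskip\noindent\textbf{Step 4: the cut.} By Menger's theorem, we can disconnect sources from sinks by deleting at most $\delta4^J$ vertices. Let $P_J$ be the union of the remaining vertices that are still connected to a source. In $\Q$, its boundary consists of faces of deleted or wild cubes. So the perimeters are bounded, and a subsequence converges in $L^1$ to a set $P$, which has the stated separation property. Let $F\subset J_u$ be compact, and $A\Subset\Q\sm F$ open. The wild cubes of level $J$ have total volume at most $CM2^{-J}$. Hence those meeting $\overline A$ have total perimeter at most $C\hs(J_u\sm F)+o(1)$. It follows that $\hs(A\cap\partial^*P)\le6\delta+C\hs(J_u\sm F)$. Let $A$ increase to $\Q\sm F$, and then $F$ to $J_u$.
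\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:korn}]
Choose $j_0\le C\log(M/\delta)$ such that the points which are not $j_0$-regular have volume at most $\delta$. Summing \eqref{neigh} over the levels and using approximate continuity, we get $|u(x)-a_Q(x)|\le C$ at a.e.\ $j_0$-regular point $x$ of a cube $Q$ of level $j_0$. Apply Lemma~\ref{l:cut}, with $\delta/(C64^{j_0})$ in place of $\delta$, to all the pairs of cubes satisfying its hypothesis. Let $(P_i)$ be the partition generated by the resulting sets. If the regular parts of two cubes both meet $P_i$ in positive measure, their rigid motions differ by at most $\exp(C\log^2(M/\delta))$ on $\Q$. Take one of these motions as $a_i$, or $a_i=0$ if there is none.
\end{proof}

\section{The local estimate}\label{s:local}

\subsection{Stable pairs}
A \emph{competitor} for $u$ in an open set $A$ is a function $v\in GSBD^2(A)$ with $\{v\ne u\}\Subset A$. A pair $(u,\Gamma)$ with $J_u\subset\Gamma$ is \emph{stable} in $A$ if $\|\E u\|_A^2\le\|\E v\|_A^2+\hs(A\cap J_v\sm\Gamma)$ for all competitors. This notion is invariant under the rescaling $u\mapsto r^{-1/2}u(x+r\,\cdot)$. Testing with $u\chi_{A\sm B_r(x)}$ and with $(u+v)/2$, we get
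\begin{gather}
\|\E u\|^2_{B_r(x)}\le4\pi r^2\qquad\text{if }B_r(x)\subset A,\label{morrey}\\
\|\E(u-v)\|_A^2\le2\big(\|\E v\|_A^2-\|\E u\|_A^2\big)+4\hs(A\cap J_v\sm\Gamma).\label{mid}
\end{gather}

\begin{lem}\label{l:smooth}
Let $(u,\Gamma)$ be stable in $B_1$, $\theta=\hs(\Gamma\cap B_1)$ and $\eta=\|\E u\|_{B_1}^2$. There is an equilibrium $v$ in $B_{1/16}$ with $\|\E v\|^2_{B_{1/16}}\le C\eta$ and
\[
\|\E(u-v)\|^2_{B_{1/16}}\le C\min\{\theta,\theta^2+\theta\eta\}.
\]
\end{lem}

\begin{proof}
By \eqref{morrey}, it suffices to prove the bound $C(\theta^2+\theta\eta)$ for small $\theta$; otherwise take $v=0$. Let $\frac18\le r\le1$, and let $v$ be an equilibrium in $B_r$ with $\|\E v\|^2_{B_r}\le C\eta$. Put $\Psi=\|\E(u-v)\|_{B_r}$, and apply Theorem~\ref{t:ccs} to $u-v$ to get $w$ and $\omega$. Adding a rigid motion to $v$, we may assume $\|w\|_{H^1}\le C\Psi$.

By slicing, there is $\rho\in(r/2,3r/4)$ such that $\|w\|_{H^1(\partial B_\rho)}\le C\Psi$, while $\omega\cap\partial B_\rho$ has small area and has perimeter at most $C\theta$ in the sphere. The isoperimetric inequality on the sphere gives $\hs(\omega\cap\partial B_\rho)\le C\theta^2$. Let $v'$ be the equilibrium in $B_\rho$ with boundary value $w$. Since $H^1(\partial B_\rho)\subset W^{2/3,3}(\partial B_\rho)$, elliptic $L^p$ theory gives $\|\nabla v'\|_{L^3}\le C\Psi$.

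Put $\bar v=v+v'$. By stability, $\|\E u\|_{B_\rho}^2\le\|\E\bar v\|_{B_\rho}^2+C\theta^2$. Now $u-\bar v=(u-v-w)+(w-v')$, where the first term vanishes outside $\omega$ and the second is in $H^1_0(B_\rho)$. Since $|\omega|\le C\theta^{3/2}$ and $|\E v|\le C\eta^{1/2}$ in $B_\rho$,
\begin{align*}
\|\E(u-\bar v)\|^2_{B_\rho}&\le C\theta^2-2\langle\E\bar v,\E(u-\bar v)\rangle_{B_\rho}\le C\theta^2+C\|\E\bar v\|_{\omega\cap B_\rho}\Psi\\
&\le C\theta^2+C(\theta^{3/4}\eta^{1/2}+\theta^{1/4}\Psi)\Psi\le C(\theta^2+\theta\eta)+C\theta^{1/4}\Psi^2.
\end{align*}
Start from $v=0$, $r=1$, and apply this step four times, halving $r$ each time.
\end{proof}

\subsection{Chains}
For a stable pair $(u,\Gamma)$, a crack $\Gamma'\subset\Gamma$ and $0<\kappa\le1$, define the deviation from minimality
\[
\Dev^\kappa(u,\Gamma',\Gamma;A)=\sup_v\big\{\G(u,\Gamma;A)-\G(v,\Gamma'\cup J_v;A)-\kappa\|\E(u-v)\|_A^2\big\},
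\]
where $v$ ranges over the competitors in $A$. It is nonnegative, it decreases in $\kappa$, and it vanishes if $\Gamma'=\Gamma$. Gluing competitors shows that it is monotone in $A$ and superadditive on disjoint open sets. By \eqref{mid}, every competitor satisfies, with all quantities taken in $A$,
\begin{equation}\label{quasi}
\hs\big(\Gamma\sm(\Gamma'\cup J_v)\big)\le3\big(\|\E v\|^2-\|\E u\|^2\big)+5\hs(J_v\sm\Gamma)+\Dev^1(u,\Gamma',\Gamma;A).
\end{equation}

A \emph{chain} of length $n$ is a sequence of stable pairs $(u_k,\Gamma_k)$ with $\emptyset=\Gamma_0\subset\Gamma_1\subset\dots\subset\Gamma_n$. We put
\[
\D(A)=\sum_{k=1}^n\Dev^1(u_k,\Gamma_{k-1},\Gamma_k;A).
\]
Repeating the last pair lengthens a chain without changing $\D$. In the next two statements the chain is defined in $B_{20}$, and
\[
\mu=\hs\res\Gamma_n,\qquad\theta=\mu(B_{20}),\qquad\eta=\max_k\|\E u_k\|^2_{B_{20}}.
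\]
For a dyadic cube $Q$, let $c_Q=\max_k\min_\xi\|\E u_k-\xi\|_{B_{10\ell_Q}(x_Q)}$, where $\xi$ ranges over the constant symmetric matrices.

\begin{lem}\label{l:osc}
If $\theta\le1$, the cubes $Q\subset B_4$ of level $j\ge1$ satisfy $\sum_Q\ell_Qc_Q\le Cj(\sqrt\eta+\theta)$.
\end{lem}

\begin{proof}
For $x\in B_4$ and $r\le8$, put
\[
o_r(x)=r^{-3/2}\max_k\min_\xi\|\E u_k-\xi\|_{B_r(x)},\quad e_r(x)=r^{-3/2}\max_k\|\E u_k\|_{B_r(x)},\quad\mu_r(x)=\frac{\mu(B_r(x))}{r^3}.
\]
Then $\int_{B_4}\mu_r\le C\theta$. Lemma~\ref{l:smooth} and interior estimates for equilibria give, for $\sigma\le1/32$,
\[
o_{\sigma r}\le C\sigma\,o_r+C_\sigma\min\big\{\mu_r^{1/2},\ r^{1/2}(\mu_r+\mu_r^{1/2}e_r)\big\}.
\]
Fix $\sigma$ with $C\sigma^{1/2}\le\frac12$. Taking norms in $L^2(B_4)$ and using the first term of the minimum, we obtain $\|o_r\|_2\le C(\eta+\theta)^{1/2}$ for all $r$. Comparing the mean strains on successive balls then gives $\|e_r\|_2\le C\log(16/r)(\eta+\theta)^{1/2}$. Now take norms in $L^1(B_4)$ and use the second term. The quantity $O(r)=r^{-1/2}\|o_r\|_1$ satisfies
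\[
O(\sigma r)\le\tfrac12O(r)+C\log(16/r)(\sqrt\eta+\theta).
\]
Hence $O(r)\le C\log(16/r)(\sqrt\eta+\theta)$. The sum in the statement is at most $CO(11\cdot2^{-j})$.
\end{proof}

\begin{prop}\label{p:local}
If $n\ge3$ and $\theta\le\e_0$, then
\[
\mu(B_1)\le C(\log n)^5(\eta+\theta^{4/3})+\frac Cn+\D(B_{20}).
\]
\end{prop}

\begin{proof}
Choose $m$ with $h:=2^{-m}\in(n^{-5}/2,n^{-5}]$, and put $\delta=\e_0h^3$.

\smallskip\noindent\textbf{Step 1: removing piecewise rigid motions.} By \eqref{morrey}, Proposition~\ref{p:korn} applies to each $u_k$, with $\log\Lambda\le Cm^2$. It gives a function $z_k$, and we put $\bar u_k=u_k-z_k$. Let $\mathcal P_k$ be the common refinement of the partitions found for $u_1,\dots,u_k$, with $\mathcal P_0=\{\Q\}$. Its interfaces lie in $\Gamma_k\cup\Sigma'$, for a single set $\Sigma'$ with $\hs(\Sigma')\le n\delta$.

On each $P\in\mathcal P_{k-1}$, let $z'_k$ be the rigid motion which $z_k$ takes on an element of $\mathcal P_k$ of largest volume in $P$. Then $J_{z'_k}\subset\Gamma_{k-1}\cup\Sigma'$. Each time a point belongs to $G_k:=\{z_k\ne z'_k\}$, the volume of the element containing it is at least halved. By the relative isoperimetric inequality,
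\[
\sum_k|G_k|\le\sum_{P\in\mathcal P_n,\ |P|\le|\Q|/2}|P|\log_2\frac{|\Q|}{|P|}\le C\sum_{P\in\mathcal P_n}\hs(\Q\cap\partial^*P)^{4/3}\le C(\theta+n\delta)^{4/3}.
\]

\smallskip\noindent\textbf{Step 2: choice of a sphere.} At each level take a smooth partition of unity $(\varphi_Q)$, with $0\le\varphi_Q\le1$, $|\nabla\varphi_Q|\le C/\ell_Q$, and $\varphi_Q$ supported in the doubled cube. Call $Q$ \emph{heavy} if $\mu(B_{10\ell_Q}(x_Q))>\e_0\ell_Q^2$, and \emph{light} otherwise. There are at most $C\theta4^j$ heavy cubes of level $j$.

For $\rho\in(1,2)$, let $D=B_\rho$ and $S=\partial D$, and let $S_h$ be the $4h$-neighbourhood of $S$. Let $\mathcal S_j$ be the family of cubes of level $j$ with $S\cap\supp\varphi_Q\ne\emptyset$, and $N_j$ the number of heavy ones among them. A given cube belongs to $\mathcal S_j$ for a set of radii of length at most $4\ell_Q$. By averaging, Lemma~\ref{l:osc} and \eqref{morrey}, we can fix $\rho$ such that
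\begin{align}
\sum_{j=1}^m2^{-j}N_j&\le Cm\theta,&\sum_{j=1}^m\sum_{Q\in\mathcal S_j}c_Q&\le Cm^2(\sqrt\eta+\theta),\label{sph1}\\
\sum_k\hs(S\cap G_k)&\le C\theta^{4/3}+C/n,&\mu(S_h)+\sum_k\|\E u_k\|^2_{S_h}&\le Cnh.\label{sph2}
\end{align}
We also require that the traces of $z_k,z'_k$ on $S$ coincide with their restrictions.

\smallskip\noindent\textbf{Step 3: expansion of the trace.} Fix $k$, and consider cubes of level $0\le j\le m$ with $Q^*\subset\Q$. Suppose $\mu(Q^*)\le\e_0\ell_Q^2$, which is always the case at level $0$. Apply \eqref{pk} to $\bar u_k$ in $Q^*$, with $\xi$ the mean of $\E u_k$, and call $\omega_Q,w_Q,A_Q$ the resulting set, function and affine map. Both $\omega_Q$ and $\{|\bar u_k|>\Lambda\}$ fill a small fraction of $Q^*$, so $|A_Q|\le C\Lambda$ on $Q^*$. For the other cubes put $\omega_Q=Q^*$ and $w_Q=A_Q=0$. Define
\[
T_j=\sum_{Q\text{ of level }j}\varphi_QA_Q,\qquad\psi_Q=\varphi_Q(A_Q-T_{j-1}),\qquad F_k=T_0+\sum_{j=1}^m\sum_{Q\in\mathcal S_j}\psi_Q.
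\]
The sum telescopes, so $F_k=T_m$ near $S$. The function $T_0$ and each $\psi_Q$ lie in spaces of smooth functions which have bounded dimension and do not depend on $k$. Denote by $\mathcal X_Q$ the space containing $\psi_Q$; its elements vanish outside $Q^*$. Comparing the maps $A_Q$ on overlapping balls, we find
\begin{equation}\label{coef}
\|\E T_0\|_D\le C\sqrt\eta,\qquad\|\E\psi_Q\|_D\le Cc_Q\ \text{ if $Q$ is light},\qquad|\nabla\psi_Q|\le C\Lambda/h\ \text{ for all }Q.
\end{equation}
For the second bound, note that if $Q'$ has level $j-1$ and the supports of $\varphi_Q$ and $\varphi_{Q'}$ meet, then $(Q')^*\subset B_{10\ell_Q}(x_Q)$.

Let $O_k=\bigcup_{Q\in\mathcal S_m}\omega_Q$, and define
\[
\hat u_k=\chi_{\Q\sm O_k}\Big(\bar u_k+\sum_{Q\in\mathcal S_m}\varphi_Q(A_Q-w_Q)\Big).
\]
Then $\hat u_k=\bar u_k$ outside $S_h$, and $\hat u_k=\chi_{\Q\sm O_k}F_k$ near $S$. By \eqref{pk} and \eqref{sph2},
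\begin{equation}\label{hat}
\|\E\hat u_k\|_\Q^2\le\|\E u_k\|_\Q^2+Cnh,\qquad\Per(O_k)\le C(\mu(S_h)+\delta)\le Cnh.
\end{equation}
Let $\Sigma$ be the union of $\Sigma'$ and of all the sets $\partial^*(O_k\cap D)$, $\partial^*(O_k\sm D)$. By the trace inequality in $BV$, we have $\hs(\Sigma)\le Cn^2h$.

\smallskip\noindent\textbf{Step 4: competitors.} Let $H$ be the space of square integrable symmetric matrix fields on $D$, with norm $\|\cdot\|_D$. For $0\le k\le n$ put
\[
\mathcal V_k=\{v\in GSBD^2(\Q):v=0\text{ outside }D,\ J_v\subset\Gamma_k\cup\Sigma\},
\]
and let $V_k$ be the closure of $\E\mathcal V_k$ in $H$. Let $\mathcal Y_j$ be the sum of the spaces $\mathcal X_Q$ over the heavy cubes $Q\in\mathcal S_j$. Put $Y_j=\E\mathcal Y_j$, $Z_j=Y_j+\dots+Y_m$ and $f_k=\E F_k$, all restricted to $D$. An element $y$ of $\mathcal Y_j+\dots+\mathcal Y_m$ vanishes on $S$ outside a set of area
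\[
a_j:=C\sum_{i=j}^m4^{-i}N_i.
\]
Since $(\hat u_k-F_k)\chi_D\in\mathcal V_k$, inequality \eqref{hat} gives
\begin{equation}\label{upper}
\dist(f_k,V_k)^2+\|\E\hat u_k\|^2_{\Q\sm D}\le\|\E u_k\|_\Q^2+Cnh.
\end{equation}
For $y$ as above, consider the functions
\[
w=(F_k+v+y+z)\chi_D+(\hat u_k+z_k)\chi_{\Q\sm D}.
\]
They agree with $u_k$ outside $B_3$, so they are competitors for $u_k$.

First take $v\in\mathcal V_k$ and $z=z_k$. Then $\hs(J_w\sm\Gamma_k)\le a_j+\hs(\Sigma)$. Stability and \eqref{upper} yield \eqref{h1} with $\e=Cn^2h$.

Next take $v\in\mathcal V_{k-1}$ and $z=z'_k$. Now $J_w\cap D\subset\Gamma_{k-1}\cup\Sigma$, and $\hs(J_w\sm\Gamma_k)\le a_j+\hs(\Sigma)+\hs(S\cap G_k)$. By \eqref{quasi} and \eqref{upper}, for every $1\le j\le m+1$,
\begin{multline*}
\hs(D\cap\Gamma_k\sm\Gamma_{k-1})\le3\big\{\dist(f_k,V_{k-1}+Z_j)^2-\dist(f_k,V_k)^2+2a_j\big\}\\
+5\hs(S\cap G_k)+C\e+\Dev^1(u_k,\Gamma_{k-1},\Gamma_k;B_{20}).
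\end{multline*}
Minimize in $j$, sum over $k$, and apply Lemma~\ref{l:hilbert}. The vectors $x_{k,i}$ are the strains of $T_0$ and of the $\psi_Q$ with $Q$ light. By \eqref{coef} and \eqref{sph1}, we may take $L=C\Lambda/h$, and
\[
\sum_ic_i\le Cm^2(\sqrt\eta+\theta),\qquad\sum_jN_ja_j\le C\Big(\sum_j2^{-j}N_j\Big)^2\le Cm^2\theta^2.
\]
Using also \eqref{sph2}, we obtain
\[
\mu(D)\le Cm^4(\eta+\theta^2)+Cm^5\theta^2+C\theta^{4/3}+C/n+Cn^3mh+\D(B_{20}).
\]
Since $m\le C\log n$ and $h\le n^{-5}$, the proof is complete.
\end{proof}

We will use the estimate through the following consequence.

\begin{lem}[Decay]\label{l:decay}
There are $c,\alpha\in(0,1)$ with the following property. Consider a chain of length at most $n$ in $B_r(x)$, where $n\ge3$, and put $\theta(\rho)=\rho^{-2}\hs(\Gamma_n\cap B_\rho(x))$. Let $0\le r_1<r$, and assume that
\[
\D(B_\rho(x))\le d\rho^2\ \text{ for }r_1\le\rho\le r,\qquad\max\{\theta(r),d\}\le c(\log n)^{-60}.
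\]
Then $\theta(\rho)\le C(\rho/r)^\alpha+Cd$ for $r_1\le\rho\le r$, $\rho>0$.
\end{lem}

\begin{proof}
Let $\eta(\rho)=\rho^{-2}\max_k\|\E u_k\|^2_{B_\rho(x)}$ and $\phi=\theta+\eta^{3/4}$. By Lemma~\ref{l:smooth}, for $\sigma\le1/32$,
\begin{equation}\label{etadecay}
\eta(\sigma\rho)\le C\sigma\eta(\rho)+C\sigma^{-2}\big(\theta(\rho)^2+\theta(\rho)\eta(\rho)\big).
\end{equation}
Fix $\sigma$ small. If $\phi(\rho)$ is small, \eqref{etadecay} and Proposition~\ref{p:local} give, for every $n'\ge n$,
\[
\phi(\sigma\rho)\le\tfrac18\phi(\rho)+C\big((\log n')^5\phi(\rho)^{4/3}+1/n'+d\big).
\]
Choose $n'=\max\{n,\lceil\phi(\rho)^{-2}\rceil\}$; the case $\phi(\rho)=0$ is trivial. We find a constant $c'>0$ such that
\[
\phi(\rho)\le c'(\log n)^{-15}\quad\Longrightarrow\quad\phi(\sigma\rho)\le\tfrac14\phi(\rho)+Cd.
\]
Let $\sigma_1^3=c(\log n)^{-60}$. For $\sigma_1r\le\rho\le r$ we have $\theta(\rho)\le\sigma_1^3(r/\rho)^2\le\rho/r$. By \eqref{etadecay} and \eqref{morrey}, $\phi(\sigma_1r)\le C\sigma_1^{3/4}$. If $c$ is small, the implication can therefore be iterated from the radius $\sigma_1r$ down to $r_1$. This proves the lemma.
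\end{proof}

\section{Closedness of the crack}\label{s:closed}

Incremental evolutions satisfy (a), (b), (c) at their nodes. Testing each step with the previous displacement plus the increment of $g$ gives, for nodes $s<t$,
\begin{equation}\label{discrete}
\G(u(t),\Gamma(t))\le\G(u(s),\Gamma(s))+2\int_s^t\langle\E u,\E\dot g\rangle+\sum_{s<t_k\le t}V(t_{k-1},t_k)^2.
\end{equation}
For both kinds of evolution, $\|\E u(t)\|\le\|\E g(t)\|$ by (c). So the energies are bounded by a constant depending only on the data.

\begin{lem}\label{l:blocks}
Let $s<t$ be times of a quasistatic evolution, or nodes of an incremental one. Put $V=V(s,t)$ and $\Delta=\hs(\Gamma(t)\sm\Gamma(s))$. Then
\begin{gather}
\|\E u(t)-\E u(s)\|^2\le C(V+\Delta),\label{cont}\\
\Dev^\kappa(u(t),\Gamma(s),\Gamma(t);\Omega)\le3V^2/\kappa+CV(V+\Delta)^{1/2}.\label{dev}
\end{gather}
The proof of \eqref{cont} uses only {\rm(b)} and {\rm(c)}.
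\end{lem}

\begin{proof}
Let $\gamma=g(t)-g(s)$, so that $\|\E\gamma\|\le V$. Testing (c) at time $s$ with $u(t)-\gamma$ gives $\|\E u(s)\|^2\le\|\E u(t)\|^2+CV+\Delta$. By (c) at time $t$, inequality \eqref{mid} holds in $\wt\Omega$ for $u(t)$ and $v=u(s)+\gamma$. Since $J_v\subset\Gamma(t)$, we get \eqref{cont}.

Let $v\in AD(t)$. Testing (c) at time $s$ with $v-\gamma$ gives
\[
\G(u(s),\Gamma(s))\le\G(v,\Gamma(s)\cup J_v)-2\langle\E v,\E\gamma\rangle+V^2.
\]
By (d) or \eqref{discrete}, together with \eqref{cont},
\[
\G(u(t),\Gamma(t))\le\G(u(s),\Gamma(s))+2\langle\E u(t),\E\gamma\rangle+V^2+CV(V+\Delta)^{1/2}.
\]
Add the two inequalities, and use $2V\|\E(u(t)-v)\|\le\kappa\|\E(u(t)-v)\|^2+V^2/\kappa$.
\end{proof}

In $\Omega\sm K_0$, the states at finitely many times, starting with $t=0$, form a chain. By (a), its first deviation is zero.

For a quasistatic evolution we fix the following grids. The function
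\[
\zeta(t)=t+V(0,t)+\hs(\pr\cap\{\tau\le t\})
\]
is continuous and strictly increasing. Let $\T_j$ divide $[0,T]$ into $2^j$ intervals on which $\zeta$ has equal increments, and call them the \emph{blocks} of level $j$. Put $j^+=j+\lfloor j/8\rfloor$ and $\kappa_j=2^{-j/2}$, and define
\[
\D_j(A)=\sum_{[s,t]\text{ block of level }j}\ \ \sum_{s'\in\T_{j^+}\cap(s,t]}\Dev^{\kappa_j}(u(s'),\Gamma(s),\Gamma(s');A).
\]
By \eqref{dev} and the Cauchy--Schwarz inequality, $\D_j(\Omega)\le C2^{j/8}2^{-j/2}$. Since $\D_j$ is superadditive, Vitali's covering lemma shows that the centres of the balls $B_r(x)\subset\Omega$ with $\D_j(B_r(x))>2^{-j/4}r^2$ form a set of $\hs_\infty$ content at most $C2^{-j/8}$. These contents are summable. Hence for $\hs$-a.e.\ $x\in\Omega$ and all $j\ge j(x)$,
\begin{equation}\label{ae}
\D_j(B_r(x))\le2^{-j/4}r^2\qquad\text{whenever }B_r(x)\subset\Omega.
\end{equation}

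\begin{proof}[Proof of Theorem~\ref{t:closed}]
Restricting the evolution, we may assume $t=T$. Put $\theta(x,r)=r^{-2}\hs(\Gamma(T)\cap B_r(x))$.

\smallskip\noindent\textbf{Step 1: the density bound.} For every $n$ we can divide $[0,T]$ into at most $Cn$ intervals, each of which has $V\le1/n$ or is a single step of an incremental evolution. A single step has zero deviation. So by \eqref{dev} the corresponding chain has $\D(\Omega\sm K_0)\le Cn^{-1/2}$.

Suppose that $B_r(x)\subset\Omega\sm K_0$ and $\theta(x,r)<|\log r|^{-61}$. Let $y\in B_{r/2}(x)$, $\rho_0=r/2$ and $\rho_{l+1}=\rho_l^2$. Apply Lemma~\ref{l:decay} in $B_{\rho_l}(y)$, with $n=\lceil\rho_l^{-10}\rceil$ above, $r_1=\rho_{l+1}$ and $d=C\rho_l$. If $r_0$ is small, its hypothesis holds for $l=0$. Its conclusion $\theta(y,\rho_{l+1})\le C\rho_l^\alpha$ implies the hypothesis for $l+1$. So $\Gamma(T)$ has lower density zero at every point of $B_{r/2}(x)$. Being rectifiable, it has measure zero in this ball, and $x\notin K(T)$. This proves \eqref{density}.

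\smallskip\noindent\textbf{Step 2: closedness.} At $\hs$-a.e.\ $x\in\Omega\sm(\Gamma(T)\cup K_0)$, estimate \eqref{ae} holds and $\theta(x,r)\to0$ as $r\to0$. Choose $j$ large, and then $r$ with $\theta(x,r)\le j^{-61}$. Lemma~\ref{l:decay}, applied to the chain of the times $\T_j$ with $d=2^{-j/4}$ and $r_1=0$, gives
\[
\theta(x,2^{-j/\alpha}r)\le C2^{-j/4}\le(2j)^{-61}.
\]
We can therefore repeat the argument with $2j,4j,\dots$. It yields radii $\rho_l\to0$ with $\theta(x,\rho_l)\le C_x\rho_l^{\alpha/8}$. By \eqref{density}, $x\notin K(T)$.

Finally, in a ball contained in $\Omega\sm K(T)$ the function $u(T)$ is in $H^1$ by Theorem~\ref{t:ccs}. It is an equilibrium by (c), and so it is analytic.
\end{proof}

\section{Griffith's criterion}\label{s:griffith}

\begin{proof}[Proof of Theorem~\ref{t:griffith}]
Call the elements of $\bigcup_j\T_j$ \emph{grid times}. For a.e.\ $y\in\pr$, the time $\tau(y)$ is not a grid time; let $I_j(y)=[s_j(y),t_j(y)]$ be the block of level $j$ containing it. Each block of level $j$ carries a measure at most $C2^{-j}$ of $\pr$, and the crack grows by more than $j^22^{-j}$ in at most $C2^j/j^2$ blocks.

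We use this remark and the Borel--Cantelli lemma, together with rectifiability and Egorov's theorem. They reduce the proof to a.e.\ point of a Borel set $G\subset\pr$ with the following properties. The set $G$ lies in a graph $\M$ with small and uniformly continuous gradient. For all $y\in G$, $\rho\le r_G$ and $j\ge j_G$:
\begin{itemize}
\item[(G1)] $B_\rho(y)\subset\Omega\sm K_0$, and $\hs(B_\rho(y)\cap\Gamma(T)\sm\M)\le\e(\rho)\rho^2$, where $\e(\rho)$ is small and tends to $0$ with $\rho$;
\item[(G2)] \eqref{ae} holds at $y$, and $\hs(\Gamma(t_j(y))\sm\Gamma(s_j(y)))\le j^22^{-j}$;
\item[(G3)] for a grid time $s>\tau(y)$, the set $\Gamma(s)$ has density one at $y$; for a grid time $s<\tau(y)$ it has density zero, and the two traces of $u(s)$ on $\M$ at $y$ exist and agree.
\end{itemize}

\smallskip\noindent\textbf{Step 1: the opening at unbroken points.} Fix a grid time $s$. Apply Theorem~\ref{t:ccs} and Korn's inequality to $u(s)$ on the two sides of $\M$ in $B_\rho(y)$, and let $b_{y,\rho}$ be the difference of the two rigid motions so obtained. By \eqref{morrey} and (G1),
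\begin{equation}\label{bb}
|b_{y,\rho}-b_{y',\rho'}|\le C\rho^{1/2}\ \text{ on }B_\rho(y)\qquad\text{if }B_{\rho'}(y')\subset B_\rho(y),\ \rho'\ge\rho/4.
\end{equation}
Suppose $\tau(y)>s$. Summing \eqref{bb} over dyadic radii and using (G3), we get $|b_{y,\rho}(y)|\le C\rho^{1/2}$. Put $w(\rho)=\rho^{1/2}|\nabla b_{y,\rho}|$. Again by \eqref{bb},
\[
w(\rho)\le C+C(\rho/R)^{1/2}w(R)\qquad\text{for }\rho\le R.
\]
Every $y'\in G\cap B_{R/2}(y)$ with $\tau(y')\ge\tau(y)$ satisfies $|b_{y,R}(y')|\le CR^{1/2}$. So these points lie within $CR/w(R)$ of a line, and their set $E_R(y)$ has area at most $CR^2/w(R)$.

On the other hand, split $G$ into $CR^{-2}$ sets of diameter less than $R/2$. In each of them, the points $y$ with $\hs(E_R(y))<R^2|\log R|^{-2}$ have area at most $R^2|\log R|^{-2}$. By the Borel--Cantelli lemma, for a.e.\ $y$ and all small dyadic $R$ we have $w(R)\le C|\log R|^2$, for all grid times $s<\tau(y)$ at once. Choosing $R$ close to $\rho^{1/2}$, we conclude that $w(\rho)\le C$. After a further reduction of $G$ and $r_G$,
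\begin{equation}\label{open}
|b_{y,\rho}|\le C\rho^{1/2}\ \text{ on }B_\rho(y)\qquad\text{for all }y\in G,\ \rho\le r_G,\text{ and grid times }s<\tau(y).
\end{equation}

\smallskip\noindent\textbf{Step 2: scales at which the past is invisible.} For $y\in G$ put
\[
\theta_j(y,\rho)=\rho^{-2}\hs\big(\Gamma(s_j(y))\cap B_\rho(y)\big),\qquad R_j(y)=\max\{\rho\le r_G:\theta_j(y,\rho)\le j^{-61}\}.
\]
This is well defined by (G3) and left continuity. Throughout, $j$ is large, uniformly on $G$. Lemma~\ref{l:decay}, applied to the chain of the times $\T_j\cap[0,s_j(y)]$, gives
\begin{equation}\label{past}
\theta_j(y,\rho)\le C(\rho/R_j(y))^\alpha+C2^{-j/4}\qquad\text{for }\rho\le R_j(y).
\end{equation}
Moreover $R_j(y)\le2^{-j/3}$. Otherwise, by (G2), the lemma would apply at the radius $R_j(y)$ also to the chain ending at $t_j(y)$, contradicting the fact that $\Gamma(t_j(y))$ has density one at $y$.

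Thus $|\log R_j(y)|$ grows at least linearly in $j$. Since $j^+/j\to9/8>1.1$, we have $R_{j^+}(y)\le R_j(y)^{1.1}$ for infinitely many $j$. In other words, each $y\in G$ belongs, for infinitely many $j$, to one of the sets
\[
Z_{j,q}=\{y\in G:2^{-q-1}<R_j(y)\le2^{-q},\ R_{j^+}(y)\le2^{-1.1q}\},\qquad q\in\mathbb N,\ q\ge j/3-1.
\]
Let $y\in Z_{j,q}$ and $s=s_{j^+}(y)$. Replacing $\Gamma'$ by $\emptyset$ increases a deviation by at most the area of $\Gamma'$. So \eqref{ae} and \eqref{past} give, for some constant $\gamma>0$,
\begin{equation}\label{almost}
\Dev^{\kappa_j}(u(s),\emptyset,\Gamma(s);B_\rho(y))\le C2^{-\gamma j}\rho^2\qquad\text{for }\rho\le2^{-1.02q}.
\end{equation}
With $c_0=c(\log3)^{-60}$, we also have
\begin{equation}\label{nondeg}
\theta_{j^+}(y,\rho)\ge c_0\qquad\text{for }2^{-1.08q}\le\rho\le2^{-1.02q}.
\end{equation}
Indeed, if this failed, Lemma~\ref{l:decay} would apply to the chain made of the single pair $(u(s),\Gamma(s))$. It would give $\theta_{j^+}(y,2^{-1.09q})\le(j^+)^{-61}$, contradicting $R_{j^+}(y)\le2^{-1.1q}$.

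\smallskip\noindent\textbf{Step 3: blow-up at grid times.} Take any sequences $j_l\to\infty$, $y_l\in Z_{j_l,q_l}$ and $\rho_l\in[2^{-1.07q_l},2^{-1.03q_l}]$. Let $(U_l,\Gamma_l)$ and $\M_l$ be the rescalings, about $y_l$ and by the factor $\rho_l$, of the state at time $s_{j_l^+}(y_l)$ and of $\M$. We pass to subsequences freely. The graphs $\M_l$ converge in $C^1_{\rm loc}$ to a plane $\Pi$.

Subtract a rigid motion from $U_l$. By Theorem~\ref{t:ccs}, (G1) and \eqref{open}, in each ball $B_R$ the functions $U_l$ agree with a bounded sequence of $H^1(B_R\sm\M_l)$, outside sets $\omega_l$ with $\Per(\omega_l)\to0$. So $U_l\chi_{B_R\sm\omega_l}\to U$ in $L^2(B_R)$, for a map $U$ which belongs to $H^1(B_R\sm\Pi)$ for every $R$. Let $\lambda$ be the weak$^*$ limit of the measures $\G(U_l,\Gamma_l;\cdot)$. By Theorem~\ref{t:cc}, $\lambda\ge\G(U,J_U;\cdot)$, and this lower bound holds separately for the bulk and the surface parts.

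Let $W$ be a competitor for $U$ in $B_\rho$, with $\lambda(\partial B_\rho)=0$. Let $\rho<\rho'<R$, and let $\varphi\in C_c^\infty(B_{\rho'};[0,1])$ equal $1$ near $\overline B_\rho$. Define $W_l=W$ in $B_\rho$, $W_l=U_l$ outside $B_{\rho'}$, and
\[
W_l=\big(\varphi U+(1-\varphi)U_l\big)\chi_{B_R\sm\omega_l}\qquad\text{in }B_{\rho'}\sm B_\rho.
\]
Test \eqref{almost} with $W_l$. Since $\kappa_{j_l}\to0$, we get
\[
\lambda(B_\rho)\le\G(W,J_W;B_\rho)+C\lambda(\overline B_{\rho'}\sm B_\rho)+CR(\rho'-\rho).
\]
Let $\rho'\downarrow\rho$. The choice $W=U$ shows that $\lambda=\G(U,J_U;\cdot)$. Hence $\E U_l\to\E U$ in $L^2_{\rm loc}$ and $\hs\res\Gamma_l\stackrel*\rightharpoonup\hs\res J_U$. A general $W$ gives (ii). From \eqref{nondeg},
\begin{equation}\label{nondeg2}
\hs(J_U\cap B_\rho)\ge c_0\rho^2\qquad\text{for all }\rho>0.
\end{equation}
Finally, let $y'=\lim(y'_l-y_l)/\rho_l$, where $y'_l\in G$ and $\tau(y'_l)>s_{j_l^+}(y_l)$. Then \eqref{open} passes to the limit. With \eqref{morrey} and the Korn and trace inequalities, it shows that the jump $[U]$ satisfies
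\begin{equation}\label{jump}
\int_{\Pi\cap B_\rho(y')}|[U]|^2\dd\hs\le C\rho^3\qquad\text{for all }\rho>0.
\end{equation}

\smallskip\noindent\textbf{Step 4: porosity.} There is $\e_1>0$ such that the following holds for large $j$, $y\in Z_{j,q}$ and $2^{-1.07q}\le\rho\le2^{-1.03q}$. The set $\M\cap B_\rho(y)$ contains a point at distance at least $\e_1\rho$ from $\{y'\in G:\tau(y')>s_{j^+}(y)\}$. If not, Step 3 would produce a limit satisfying \eqref{jump} at every $y'\in\Pi\cap B_1$. Then $[U]=0$ a.e.\ in $\Pi\cap B_1$, contradicting \eqref{nondeg2}.

So, for a block $I$ of level $j^+$, the set $Z_{j,q}\cap\{\tau\in I\}$ is porous in $\M$ at all these scales. Subdivide the base of the graph into squares repeatedly. At each subdivision, a fixed fraction of each remaining square can be discarded. We obtain $\beta>0$, depending on $G$, such that
\begin{equation}\label{porous}
\hs\big(Z_{j,q}\cap\{\tau\in I\}\cap B_r(x)\big)\le C2^{-\beta q}r^2\qquad\text{for }x\in G,\ 2^{-1.06q}\le r\le2^{-1.04q}.
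\end{equation}

\smallskip\noindent\textbf{Step 5: from grid times to the breaking time.} For a block $I=[s,t]$ of level $i$, let $s'$ be the point of $\T_{i+1}$ in its interior, and define the measure
\[
\lambda_I(A)=\|\E u(s')-\E u(s)\|_A^2+\hs(A\cap\Gamma(s')\sm\Gamma(s)).
\]
By \eqref{cont}, the masses of these measures add up to at most $C$ at each level. Let $\nu=\hs\res(Z_{j,q}\cap\{\tau\in I\})$. By Besicovitch's covering theorem,
\[
\nu\big(\{x:\lambda_I(B_r(x))>i^2q^3\nu(B_r(x))\text{ for some }r\}\big)\le C\lambda_I(\wt\Omega)\,i^{-2}q^{-3}.
\]
The right-hand side is summable over $I$, $i$, $q$ and $j\le3q+3$. By the Borel--Cantelli lemma and \eqref{porous}, a.e.\ $x\in G$ has the following property. If $x\in Z_{j,q}$ with $j$ large, $i\ge j^+$ and $2^{-1.06q}\le r\le2^{-1.04q}$, then
\[
\lambda_{I_i(x)}(B_r(x))\le Ci^2q^3\min\{2^{-\beta q}r^2,2^{-i}\}.
\]
Splitting the sum at $i=4q$, we get
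\[
\sum_{i\ge j^+}\lambda_{I_i(x)}(B_r(x))^{1/2}\le Cq^4\big(2^{-\beta q/2}r+2^{-2q}\big)=o(r)\qquad\text{as }j\to\infty.
\]
Now $s_{i+1}(x)$ is either $s_i(x)$ or the point $s'$ of the block $I_i(x)$. Moreover, $\tau(x)$ is a continuity time, so by \eqref{cont} the strain and the crack at time $s_i(x)$ converge to those at time $\tau(x)$. Therefore
\begin{equation}\label{same}
\|\E u(\tau(x))-\E u(s_{j^+}(x))\|^2_{B_r(x)}+\hs\big(B_r(x)\cap\Gamma(\tau(x))\sm\Gamma(s_{j^+}(x))\big)=o(r^2).
\end{equation}

\smallskip\noindent\textbf{Step 6: conclusion.} For such an $x$, choose $j_l\to\infty$ with $x\in Z_{j_l,q_l}$, and put $r_l=2^{-1.05q_l}$. Step 3, with $y_l=x$ and $\rho_l=r_l$, together with \eqref{same}, gives the stated convergences and (ii).

The first half of (i) is \eqref{nondeg2}. Suppose that $J_U$ contains a disc centred at $0$. By (ii), $U$ solves the traction-free problem on both sides of the disc, so it is smooth up to the disc on both sides. By \eqref{jump} with $y'=0$, the two traces have the same value $U(0)$ at the origin. Cutting off $U-U(0)$ between $B_\rho$ and $B_{2\rho}$ then costs $O(\rho^3)$ in elastic energy and saves an area $\pi\rho^2$. This contradicts (ii) for small $\rho$, and (i) follows.

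To obtain (iii), use $W=U\circ(\mathrm{id}+sX)^{-1}$ in (ii) and differentiate at $s=0$.
\end{proof}

\section{Existence and convergence of the time discretization}\label{s:exist}

The scheme is that of \cite{FL,FS}. Its crucial step is the jump transfer lemma, which in dimension three we deduce from Proposition~\ref{p:korn}.

\begin{lem}\label{l:transfer}
Let $\Gamma_n\supset K_0$ be cracks in $\overline\Omega$. For $i\in\mathbb N$, let $u^i_n\rightsquigarrow u^i$ in $\wt\Omega$, with bounded energies and with $J_{u^i_n}\subset\Gamma_n$ for large $n$. Put $\Gamma=K_0\cup\bigcup_iJ_{u^i}$. For every $v\in AD(t)$ and $\e>0$ there are $v_n\in AD(t)$ such that, along a subsequence,
\[
\limsup_n\big(\|\E v_n\|^2+\hs(J_{v_n}\sm\Gamma_n)\big)\le\|\E v\|^2+\hs(J_v\sm\Gamma)+C_v\e.
\]
\end{lem}

\begin{proof}
We may assume that the measures $\G(u^i_n,J_{u^i_n};\cdot)$ converge weakly$^*$ for each $i$. Their limits have finite upper $2$-density $\hs$-a.e. Fix such a point $x\in J_v\cap J_{u^i}$, at which the two jump sets have the same tangent plane. Write $u_n=u_n^i$, let $p$ be the signed distance from that plane, and $B^\pm=B_{2r}(x)\cap\{\pm p>0\}$. For a.e.\ such $x$, at least one side has density zero for $A^\infty$; let it be $B^-$. Then there are $a\in\R^3$ and $c_x>0$ such that, for every $s>0$,
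\[
\lim_{r\to0}\limsup_n\,r^{-3}\big(|B^-\cap\{|u_n-a|>s\}|+|B^+\cap\{|u_n-a|<2c_x\}|\big)=0.
\]
Apply Proposition~\ref{p:korn} to $r^{-1/2}u_n(x+r\,\cdot)$, with $\delta=\e^2$, and scale back. The number of pieces is bounded independently of $r$ and $n$, and $u_n$ is within $\Lambda r^{1/2}$ of the rigid motions outside a volume $\e^2r^3$. Let $P_n$ be the union of the pieces whose rigid motion differs from $a$ by more than $c_x$ somewhere in $B_{2r}(x)$. Such a motion is within $2s$ of $a$ only on a volume $Csr^3/c_x$. Taking $s$ small, we find for small $r$ and large $n$
\begin{equation}\label{Pn}
|(P_n\cap B_{2r}(x))\triangle B^+|\le C\e^2r^3,\qquad\hs(B_{2r}(x)\cap\partial^*P_n\sm\Gamma_n)\le C\e^2r^2.
\end{equation}
Suppose $x\in\partial\Omega$. We may assume that $\partial\Omega$ has the same tangent plane and, passing to the complement of $P_n$ if necessary, that $B^+$ is the outer side. We add $B_{2r}(x)\sm\Omega$ to $P_n$. Since $\Gamma_n\subset\overline\Omega$, the trace inequality in $BV$ shows that \eqref{Pn} persists in $B_r(x)$.

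In all cases, we cut $P_n$ along two planes chosen by Fubini's theorem. In this way we may assume that, in $B_r(x)$, it contains $\{p>2\e r\}$ and avoids $\{p<-2\e r\}$, and that its boundary outside $\Gamma_n$ has area at most $C\e r^2$.

The jump of $v$ in the caps $B_r(x)\cap\{\pm p>\e r\}$ has area $o(r^2)$. By Theorem~\ref{t:ccs} and Sobolev extension, there are $v^\pm\in H^1(B_r(x))$ with $\|\E v^\pm\|_{B_r(x)}\le C_\e\|\E v\|_{B_r(x)}$, which agree with $v$ in the caps outside sets of perimeter $o(r^2)$. At boundary points we take $v^+=g(t)$. Let $v_n=v^+$ in $B_r(x)\cap P_n$, and $v_n=v^-$ in $B_r(x)\sm P_n$. Then $\hs(\overline{B_r(x)}\cap J_{v_n}\sm\Gamma_n)\le C\e r^2$, provided that $\hs(J_v\cap\partial B_r(x))=0$.

By the Vitali--Besicovitch theorem, finitely many disjoint closed balls of this kind cover $J_v\cap\bigcup_iJ_{u^i}$ up to measure $\e$. We can require that $\sum r^2\le C\hs(J_v)$, that their total volume is arbitrarily small, and that those centred in $\Omega$ lie in $\Omega$. Modify $v$ as above in each of them.
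\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:exist}]
Incremental evolutions exist by Theorem~\ref{t:cc}. By that theorem and Helly's theorem, we may assume that $u_n(t)\rightsquigarrow u(t)$ for $t\in\T$, and that $\hs(\Gamma_n(t))\to\Theta(t)$ for all $t$. Define, for all $t\in[0,T]$,
\[
\Gamma(t)=K_0\cup\bigcup_{s\in\T,\ s\le t}J_{u(s)}.
\]
For $t\in\T$, every weak$^*$ limit of $\hs\res\Gamma_n(t)$ dominates $\hs\res\Gamma(t)$. In particular (a) and (b) hold. By (c) for $u_n$ and Lemma~\ref{l:transfer},
\[
\limsup_n\|\E u_n(t)\|^2\le\|\E v\|^2+\hs(J_v\sm\Gamma(t))\qquad\text{for }t\in\T,\ v\in AD(t).
\]
The choice $v=u(t)$ shows that $\E u_n(t)\to\E u(t)$ strongly, and then (c) follows for $t\in\T$.

For $t\notin\T$, choose $s_l\in\T$ with $s_l\uparrow t$ and $u(s_l)\rightsquigarrow u(t)$. Then $J_{u(t)}\subset\Gamma(t)$. Test (c) at time $s_l$ with $v+g(s_l)-g(t)$. Since $\Gamma(s_l)\uparrow\Gamma(t)$, we get (c) at time $t$, and $\E u(s_l)\to\E u(t)$ strongly.

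By \eqref{cont}, $\E u_n(t)\to\E u(t)$ at every continuity point of $\Theta$. So we can pass to the limit in \eqref{discrete}, and obtain the inequality $\le$ in (d), first for $t\in\T$ and then for all $t$. Conversely, (c) and \eqref{cont} give, in the notation of Lemma~\ref{l:blocks},
\[
\G(u(t),\Gamma(t))\ge\G(u(s),\Gamma(s))+2\int_s^t\langle\E u,\E\dot g\rangle-V^2-CV(V+\Delta)^{1/2}.
\]
Summing over finer and finer partitions gives the opposite inequality. Hence (d) holds, and $\Theta(t)=\hs(\Gamma(t))$ for $t\in\T$.

It follows that $\hs\res\Gamma_n(t)\stackrel*\rightharpoonup\hs\res\Gamma(t)$ for $t\in\T$. So each point of $K(t)$ is a limit of points of $K_n(t)$. Conversely, let $x\in\Omega\sm K_0$ be a cluster point of a sequence $x_n\in K_n(t)$. The uniform bound \eqref{density} shows that $\Gamma(t)$ has positive area in every ball centred at $x$. Thus $x\in K(t)$.
\end{proof}

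\end{document}
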